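# Generic simplicity of the Lyapunov spectrum without fiber bunching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poletti proved that the top Lyapunov exponent is positive for an open and dense set of fiber-bunched symplectic cocycles over time-one maps of Anosov flows and over partially hyperbolic maps with compact center leaves. We remove the fiber-bunching hypothesis from both theorems. For time-one maps and for circle center leaves we prove more: an open and dense set of all Hölder or smooth cocycles has simple spectrum, and the analogous statement holds for every semisimple linear group. The same proof applies to hyperbolic measures with local product structure. There it establishes the open-and-dense form of Viana's simplicity conjecture, previously known under fiber bunching.

## 1. Results

### 1.1. Setting

Let $f$ be a diffeomorphism of a closed manifold $M$ preserving a probability measure $\mu$. For a closed linear group $G$, let $\mathcal C(G)$ be any one of the spaces $C^{r,\beta}(M,G)$, with $r\ge0$ an integer, $\beta\in[0,1]$ and $r+\beta>0$, or $C^\infty(M,G)$. This is a Baire space of $\alpha$-Hölder maps, where $\alpha=\min(1,r+\beta)$.

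For $B:M\to GL(V)$ put $B^n(x)=B(f^{n-1}x)\cdots B(x)$ and $B^{-n}(x)=B^n(f^{-n}x)^{-1}$. Let $L_1(B)\ge L_2(B)\ge\cdots$ be the $\mu$-integrals of the Lyapunov exponents, counted with multiplicity. When $\mu$ is ergodic, these are the exponents themselves.

We consider three types of base system.

**Type (H).** The map $f$ has Hölder derivative, and $\mu$ is ergodic, non-atomic, hyperbolic and has local product structure [V]. We only use that some Pesin rectangle carries a product probability measure that is absolutely continuous with respect to $\mu$.

**Type (F).** The map $f$ is the time-one map of a $C^2$ Anosov flow. The measure $\mu$ is flow-invariant, gives no mass to closed orbits, and has local product structure transversally to the flow. SRB measures are of this type, so it contains class **B** of [P].

**Type (A).** This is class **A** of [P]. The map $f$ is partially hyperbolic, and its center leaves $K_{\tilde x}$ are compact and form a fiber bundle over $\tilde M$. The measure $\mu$ is ergodic with zero center exponents. Its projection $\tilde\mu$ has full support and is locally equivalent to a product measure. We use the following properties of this class ([P, §§3.1, 5, 7], based on [AV2]).

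- The quotient map $\tilde f$ is a hyperbolic homeomorphism.
- For $\tilde y\in W^{s/u}_{\rm loc}(\tilde x)$, sliding a bounded distance along strong leaves defines a homeomorphism $K_{\tilde x}\to K_{\tilde y}$. These holonomies vary continuously and commute with $f$.
- The measure $\mu$ has a disintegration $\nu_{\tilde x}$ along center leaves that is defined everywhere, is weak\* continuous, and is invariant under $f$ and under the holonomies.

We say that the system has **type (A$_c$)** if, in addition, there is a small open rectangle in $\tilde M$ with this property: for each of its points $\tilde o$, the self-maps of $K_{\tilde o}$ defined by $su$-quadrilaterals in the rectangle commute on $\operatorname{supp}\nu_{\tilde o}$.

This holds for direct products and for extensions by torus translations. *It always holds when the center is one-dimensional.* Indeed, these self-maps are then orientation-preserving circle homeomorphisms preserving $\nu_{\tilde o}$. The rotation number is a homomorphism on the group of such maps. So every commutator has a fixed point, and therefore fixes $\operatorname{supp}\nu_{\tilde o}$ pointwise.

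### 1.2. Previous results

Poletti [P, Theorems A and B] proved that $L_1>0$ on an open and dense subset of the *fiber-bunched* Hölder $Sp(2d,\mathbb R)$-cocycles over his two classes. Avila, Santamaria and Viana [ASV] proved a similar result for fiber-bunched cocycles over accessible volume-preserving maps. Poletti and Viana [PV] gave a simplicity criterion, and open sets of examples, over certain partially hyperbolic skew products.

For type (H), Viana [V] proved that $L_1>0$ on an open and dense set of $SL(d)$-cocycles, with no bunching. This was extended to other semisimple groups in [B+]. Viana conjectured [V, p. 648] that the spectrum is typically simple. This is known for *fiber-bunched* cocycles over shifts [BV, AV1] and over hyperbolic SRB measures [BPV]. The recent criterion of [MOP] also assumes fiber bunching. Without bunching, [BPV] asks even for open sets with simple spectrum that do not come from a dominated splitting.

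### 1.3. New results

A group $\Gamma\subset GL(V)$ is *proximal* if the closure of $\mathbb R\Gamma$ contains an operator of rank one. Let $G^\circ$ denote the identity component of $G$.

**Theorem 1.** *Let $(f,\mu)$ have type (H), (F) or (A$_c$). Let $\tau:G\to GL(V)$ be a real representation, $\dim V\ge2$, such that $\tau(G^\circ)$ is irreducible and proximal. Then $L_1(\tau A)>L_2(\tau A)$ for all $A$ in an open and dense subset of $\mathcal C(G)$.*

**Corollary.** *Let $(f,\mu)$ have type (H), (F) or (A$_c$).*

1. *If $G$ is $Sp(2d,\mathbb R)$, or $SL(d)$ or $GL(d)$ over $\mathbb R$ or $\mathbb C$, then the $L_i$ are all distinct on an open and dense subset of $\mathcal C(G)$. (Over $\mathbb C$, multiplicity means complex dimension.) In the symplectic case they are therefore all non-zero.*
2. *If $G$ is a connected non-compact semisimple linear group, then the integrated Lyapunov vector lies in the open Weyl chamber on an open and dense subset of $\mathcal C(G)$.*

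*Proof.* For (1), apply Theorem 1 to finitely many irreducible proximal representations. Use $\Lambda^i\mathbb R^d$ in the real case, the Hermitian operators on $\Lambda^i\mathbb C^d$ in the complex case, and the span of the isotropic $i$-vectors, $i\le d$, in the symplectic case. Each time the top gap equals $L_i(A)-L_{i+1}(A)$.

For (2), each simple restricted root admits an irreducible proximal representation whose top gap is that root evaluated on the Lyapunov vector ([T]; see [BQ, Ch. 6]). ∎

**Theorem 2.** *Let $(f,\mu)$ have type (A), with center of any dimension. Then $L_1>0$ on an open and dense subset of $\mathcal C(Sp(2d,\mathbb R))$.*

Together these results contain Theorems A and B of [P]. We do not prove simplicity for type (A) with non-commuting holonomies. We also do not claim that the exceptional sets have infinite codimension.

**Method.** The proof of Theorem 1 uses no periodic orbits. If the top exponent is multiple, Ledrappier's invariance principle gives a measure on the projectivized top Oseledets space that is invariant around closed $su$-paths. Baire's theorem makes the Pesin estimates uniform on a locally dense set of such cocycles.

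The Pesin sets still move with the cocycle, so they could avoid any single local perturbation. We therefore perturb independently in every cell of a fine grid, choose closed paths at random, and resample only the cells containing certain corners.

The use of holonomies on Pesin sets goes back to [V]. The proof of Theorem 2 keeps Poletti's idea of applying Xu's theorem [X] on periodic center leaves.

Throughout, $C$ and $c$ denote positive constants that may change from line to line.

## 2. Random closed paths

### 2.1. Partitions

Let $W^s$ denote the Pesin stable manifolds in type (H), and the strong stable leaves otherwise. The construction of Ledrappier and Strelcyn [LS] gives $\kappa>0$ and a measurable partition $\xi$ such that, for almost every $x$:

- $\xi(x)\subset W^s(x)$, and $\xi(x)$ contains a leafwise neighborhood of $x$;
- $f(\xi(x))\subset\xi(fx)$;
- $\Delta(x):=\sup_{n\ge0}e^{\kappa n}\operatorname{diam}f^n(\xi(x))<\infty$.

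For a strong foliation no ergodicity is needed. One cuts local leaves by a fine finite partition with thin boundary, and refines by all preimages. We take $\kappa$ smaller than the contraction rates of the stable and unstable leaves.

By recurrence, the nested sets $(f^n\xi)(x)$ shrink to $x$. Also by recurrence, for typical $x$ every $y\in W^s(x)$ satisfies $f^ny\in\xi(f^nx)$ for some $n\ge0$. All of this holds for $W^u$ and $f^{-1}$ as well.

**Lemma 1.** *For almost every $x$, the conditional measure $\mu_x$ on $\xi(x)$ is either $\delta_x$, or gives mass $O(\rho^\theta)$ to the leafwise ball $B^s(x,\rho)$, for some $\theta=\theta(x)>0$.*

*Proof.* Put $I(x)=-\log\mu_x((f\xi)(x))$. Then
$$-\tfrac1n\log\mu_x((f^n\xi)(x))=\tfrac1n\sum_{j<n}I(f^{-j}x)\longrightarrow h(x)\in[0,\infty].$$
On the invariant set $\{h=0\}$ we have $I=0$ almost everywhere, so $\mu_x=\delta_x$.

Suppose $h(x)>0$. For some $\rho_0>0$, the times $n$ with $\xi(f^{-n}x)\supset B^s(f^{-n}x,\rho_0)$ have positive density. At these times $(f^n\xi)(x)\supset B^s(x,\rho_0\|Df^{-1}\|_\infty^{-n})$. This gives the bound. ∎

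### 2.2. Boxes

In §§2.2–5 the system has type (H), (F) or (A$_c$). The hypotheses provide a small box that is a union of *plaques* $P(a,b)$. Here $a$ labels a local (center-)stable manifold and $b$ a local (center-)unstable manifold. The plaques are, respectively, points, short orbit segments, or center leaves. They carry, respectively, the Dirac measure, the time measure, or $\nu_{\tilde x}$.

These measures are preserved by the stable holonomies $P(a,b)\to P(a,b')$ and the unstable holonomies $P(a,b)\to P(a',b)$. Stable and unstable legs in the box contract like $Ce^{-\kappa n}$ under $f^n$ and $f^{-n}$ respectively. There are laws for $a$ and $b$ such that, when $a,b$ are independent, the averaged plaque measure is absolutely continuous with respect to $\mu$.

In type (F) the holonomies are partially defined translations. We take the box so thin that paths with at most 20 legs, starting in the middle third of a plaque, stay in the box. All our paths start there.

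The laws of $a$ and $b$ have no atoms. An atom would give a set of positive $\mu$-measure whose iterates collapse onto the iterates of one plaque. In the limit, a point, a bounded orbit segment or a center leaf would have positive measure. Our hypotheses exclude this.

**Lemma 2.** *For every $\eta>0$ there are $C,\theta>0$ and a set $\Gamma$ of pairs $(a,b)$, of probability $>1-\eta$, with the following property. For every $a$, every iterated plaque $P'=f^nP(a',b')$ with $n\in\mathbb Z$, and every $\rho>0$,*
$$\operatorname{Prob}_b\{(a,b)\in\Gamma,\ \operatorname{dist}(P(a,b),P')\le\rho\}\le C\rho^\theta .$$
*The same holds with the roles of $a$ and $b$ exchanged.*

*Proof.* Fix $a$ and a *slice*, that is, a family of points $x(b)\in P(a,b)$ related by stable holonomy. We claim that if $P(a,b_1)$ and $P(a,b_2)$ both come within $\rho$ of $P'$, then $x(b_1)$ and $x(b_2)$ have leafwise distance at most $C\rho^c$.

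In type (H) this is clear. In type (F) it follows by projecting along the flow in a slightly larger flow box. In type (A$_c$), since $f^{-1}$ is Lipschitz, the projections of the two leaves to $\tilde M$ stay close for $k=\lfloor c\log(1/\rho)\rfloor$ backward iterates. So they stay in one local stable set, and $f^{-k}x(b_1)$, $f^{-k}x(b_2)$ are at bounded leafwise distance. Applying $f^k$ proves the claim.

The slices disintegrate a measure that is absolutely continuous with respect to $\mu$, and the conditional measure on a slice is the law of $x(b)$. By uniqueness of conditional measures, on almost every slice this law is absolutely continuous with respect to a countable sum of measures $\mu_x$. It has no atoms. By Lemma 1 and differentiation of measures, it satisfies a power bound on balls around almost every point.

Choose such a slice measurably for almost every $a$. Let $\Gamma$ be a large set on which the constants in the power bound are uniform. The claim now gives the lemma. ∎

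An $su$-path is a finite sequence of *corners*, with consecutive corners on a common stable or unstable leaf. Corners are counted as positions along the path. Put $N(\rho)=\lceil(\log\rho)^2\rceil$.

**Lemma 3.** *For every $q$ there is a random family of $q$ closed $su$-paths in the box, with a common base point $z_0$ and at most 16 legs each, satisfying the following.*

1. *The corners belong to a fixed finite list of random points whose laws are absolutely continuous with respect to $\mu$.*
2. *The $j$-th path has a marked interior corner $w_j$, entered by an unstable leg and left by a stable leg.*
3. *Fix any $C_0$. With probability tending to $1$ as $\rho\to0$, we have $\operatorname{dist}(f^nz,w_j)>C_0\rho$ for all $j$, all corners $z$ and all $|n|\le N(\rho)$, except for $(z,n)=(w_j,0)$.*

*Proof.* Take independent labels $a_0,b_0,\dots,a_{2q},b_{2q}$, and choose $z_0\in P(a_0,b_0)$ according to the normalized plaque measure (on the middle third, in type (F)). For $1\le i\le2q$ let $\square_i$ be the quadrilateral
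$$(a_0,b_0)\xrightarrow{s}(a_0,b_i)\xrightarrow{u}(a_i,b_i)\xrightarrow{s}(a_i,b_0)\xrightarrow{u}(a_0,b_0),$$
and let $h_i$ be its holonomy on $P(a_0,b_0)$. In all three types, the $h_i$ commute at the points we use.

If $h_{q+j}z_0=z_0$, the $j$-th path is the lift of $\square_{q+j}$, and we mark its corner over $(a_{q+j},b_{q+j})$.

Otherwise it is the lift of $\square_j,\square_{q+j},\square_j^{-1},\square_{q+j}^{-1}$, in this order. This path is closed, and we mark its first corner over $(a_j,b_j)$. Exactly one other corner lies on that plaque. It belongs to the lift of $\square_j$ starting at $h_{q+j}z_0\ne z_0$, so it is a different point.

Property (2) holds by construction. Property (1) holds because holonomies preserve plaque measures.

For (3), let $w$ be a potential marked corner, over $(a_i,b_i)$ with $i\ge1$. Let $z$ be a corner over $(a_k,b_l)$. For $n>0$, the point $f^nz$ is within $Ce^{-\kappa n}$ of $f^nP(a_k,b_0)$, which does not depend on $b_i$. For $n<0$, it is within $Ce^{-\kappa|n|}$ of $f^nP(a_0,b_l)$, which does not depend on $a_i$. By Lemma 2, the probability of a close approach with $n_0\le|n|\le N(\rho)$ is at most
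$$2\eta+C\sum_{n=n_0}^{N(\rho)}(\rho+e^{-\kappa n})^\theta .$$
This is as small as we like if we choose $\eta$ small, then $n_0$ large, then $\rho$ small.

It remains to show, for each fixed $n$, that $f^nz\ne w$ almost surely. If $(k,l)\ne(i,i)$, then $f^nP(a_k,b_l)$ is independent of $a_i$ or of $b_i$, and Lemma 2 applies. If $(k,l)=(i,i)$ and $n\ne0$, equality would put $w$ on a periodic point, closed orbit or periodic center leaf, and these form a null set. The case $(k,l)=(i,i)$, $n=0$ was settled in the construction. ∎

## 3. Holonomies on the top Oseledets space

Let $B:M\to GL(V)$ be $\alpha$-Hölder. Let $\lambda=\lambda(x)$ be its top exponent, $E_x$ the top Oseledets space, and $\pi_x$ the projection onto $E_x$ along the other Oseledets spaces.

Let $\gamma>0$, $0<\varepsilon\le\min(\gamma,\kappa\alpha)/4$ and $\ell\ge1$. Call $x$ *$(\gamma,\varepsilon,\ell)$-regular* if
$$\|B^n(x)\pi_x\|\le\ell e^{\lambda n+\varepsilon|n|},\qquad \|\pi_xB^n(x)^{-1}\|\le\ell e^{-\lambda n+\varepsilon|n|}\qquad(n\in\mathbb Z),\tag{1}$$
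$$\|B^n(x)(I-\pi_x)\|\le\ell e^{(\lambda-\gamma)n},\qquad\|(I-\pi_x)B^{-n}(x)^{-1}\|\le\ell e^{(\lambda-\gamma)n}\qquad(n\ge0).\tag{2}$$
In particular, $\|B^n(x)\|$ and $\|B^{-n}(x)^{-1}\|$ are at most $2\ell e^{(\lambda+\varepsilon)n}$ for $n\ge0$.

We use the Oseledets–Pesin theorem [BP] in the following form. Consider the invariant set where the gap below the top exponent exceeds $\gamma$ (the gap is infinite if $E_x=V$). For every $\varepsilon$, almost every point of this set is $(\gamma,\varepsilon,\ell(x))$-regular, with $\ell$ measurable and $\ell(f^nx)\le e^{\varepsilon|n|}\ell(x)$.

The next lemma is a version of Brin's argument for the Hölder continuity of Oseledets spaces.

**Lemma 4.** *Let $x$ be $(\gamma,\varepsilon,\ell)$-regular for $B$, and let $x'$ be so for $B'$. Let $\pi,\pi'$ be the corresponding projections. Put $M_\pm=B^{\pm N}(x)$ and $M'_\pm=B'^{\pm N}(x')$. If $M'_\pm M_\pm^{-1}$ and their inverses have norm at most $2$, then $\|\pi-\pi'\|\le16\ell^4e^{-\gamma N/4}$.*

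*Proof.* Let $\lambda,\lambda'$ be the top exponents. We have
$$1\le\|\pi'\|\le2\|\pi'(M'_+)^{-1}\|\,\|M_+\|\le4\ell^2e^{(\lambda-\lambda'+2\varepsilon)N}.$$
By symmetry, $e^{|\lambda-\lambda'|N}\le4\ell^2e^{2\varepsilon N}$. Hence
$$\|\pi'(I-\pi)\|\le2\|\pi'(M'_+)^{-1}\|\,\|M_+(I-\pi)\|\le8\ell^4e^{(3\varepsilon-\gamma)N},$$
$$\|(I-\pi')\pi\|\le2\|(I-\pi')(M'_-)^{-1}\|\,\|M_-\pi\|\le8\ell^4e^{(3\varepsilon-\gamma)N}.$$
Finally, $\pi'-\pi=\pi'(I-\pi)-(I-\pi')\pi$. ∎

**Ledrappier's theorem** ([L]; see also [AV2]). *Let $T$ be an automorphism of a Lebesgue probability space. Let $\xi$ be a measurable partition such that $T(\xi(x))\subset\xi(Tx)$ and $\bigvee_{n\ge0}T^n\xi$ is the partition into points. Consider a $GL(k,\mathbb R)$-cocycle that is constant on atoms of $\xi$ and is log-integrable together with its inverse. Suppose its exponents all coincide at almost every point. Then every invariant measurable family of probability measures on $\mathbb P(\mathbb R^k)$ is, mod 0, constant on atoms of $\xi$.*

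**Proposition 5.** *There are an invariant set $\Omega_B$ of full measure and a measurable family of probability measures $m_x$ on $\mathbb P(E_x)$, with $B(x)m_x=m_{fx}$, such that the following holds for $x,y,z\in\Omega_B$ on one stable (respectively unstable) leaf.*

*(a) The limit*
$$H^s_{xy}=\lim_{n\to\infty}\pi_yB^n(y)^{-1}B^n(x),\quad\text{respectively}\quad H^u_{xy}=\lim_{n\to\infty}B^{-n}(y)^{-1}B^{-n}(x)\pi_x,\tag{3}$$
*exists. Suppose $x,y$ are $(\gamma,\varepsilon,\ell)$-regular and their $n$-th forward (respectively backward) iterates are within $\Delta e^{-\kappa n}$ for all $n\geq 0$. Then $\|H_{xy}\|\le C\ell^2$, and the $n$-th term in (3) is within $C\ell^2e^{-\kappa\alpha n/2}$ of the limit. Here $C$ depends only on $\Delta,\kappa,\alpha$ and the Hölder norms of $B$ and its pointwise inverse.*

*(b) $H_{xy}=\pi_yH_{xy}\pi_x$, $\ H_{xx}=\pi_x$, $\ H_{fx,fy}B(x)=B(y)H_{xy}$, and $H_{yz}H_{xy}=H_{xz}$.*

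*(c) The isomorphism $H_{xy}:E_x\to E_y$ sends $m_x$ to $m_y$.*

*Proof.* By the Hopf argument, after removing a null set, $\lambda$, $\dim E$ and the gap are constant on stable and unstable leaves.

(a) The differences of consecutive terms in (3) are
$$\pi_yB^{n+1}(y)^{-1}\big[B(f^nx)-B(f^ny)\big]B^n(x)$$
and
$$B^{-n}(y)^{-1}\big[B(f^{-n-1}y)-B(f^{-n-1}x)\big]B^{-n-1}(x)\pi_x .$$
Both have norm at most $C\ell^2e^{(2\varepsilon-\kappa\alpha)n}$.

(b) By (1) and (2), the two holonomies are also the limits of $\pi_yB^n(y)^{-1}B^n(x)\pi_x$ as $n\to\pm\infty$. This gives the first three identities. The two cases are now symmetric, and we treat the stable one. We have
$$H_{yz}H_{xy}-H_{xz}=\lim_n\pi_zB^n(z)^{-1}\,(\pi_{f^ny}-\pi_{f^nx})\,B^n(x)\pi_x .$$
The norms of the two outer factors have product $e^{o(n)}$.

Apply Lemma 4 at $f^nx$ and $f^ny$ with $N=\lfloor cn\rfloor$. Its hypothesis holds for large $n$ if $c$ is small in terms of $B,\kappa,\alpha$. It bounds the middle factor by $Ce^{4\varepsilon n-\gamma cn/4}$. Since $\varepsilon$ can be taken arbitrarily small, the limit is zero.

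(c) An invariant family $m_x$ exists by the usual averaging argument, because the fibers $\mathbb P(E_x)$ are compact. We may restrict to an invariant set where $\dim E_x=k$ and the gap exceeds a fixed $\gamma$.

Choose measurable isometries $J_x:E_x\to\mathbb R^k$. Choose measurably a point $x^*\in\xi(x)$, depending only on the atom, in the full measure set where (a) and (b) hold. Conjugate $B|E$ by $\Theta_x=J_{x^*}H_{xx^*}$. By (b), the new cocycle satisfies
$$\hat B^n(x)=J_{(f^nx)^*}\,H_{f^n(x^*),\,(f^nx)^*}\,B^n(x^*)\,J_{x^*}^{-1}\qquad(n\ge1).$$
So it is constant on atoms.

To obtain integrability we induce on $Y=\{x:\ell(x^*)\le R,\ \Delta(x)\le R\}$, which is a union of atoms. If $x,f^nx\in Y$, then (a) and the bound $\ell(f^n(x^*))\le Re^{\varepsilon n}$ give $\log\|\hat B^n(x)^{\pm1}\|\le Cn$. By Kac's lemma the induced cocycle is log-integrable, and so is its inverse.

The induced cocycle is measurably conjugate to the one induced by $B|E$, so its exponents coincide. The return time is constant on atoms, so $\xi|Y$ satisfies the hypotheses of Ledrappier's theorem for the return map. Hence $\Theta_xm_x$ is constant on the atoms in $Y$, mod 0.

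Letting $R\to\infty$ gives (c) for $y\in\xi(x)$, on an invariant set of full measure. Equivariance extends it to whole leaves. ∎

## 4. An algebraic lemma

We first record a consequence of Furstenberg's lemma [F].

**Lemma 6.** *Let $\Gamma\subset GL(k,\mathbb R)$ preserve a probability measure $m$ on $\mathbb P(\mathbb R^k)$. Then either $\Gamma$ is conjugate into $\mathbb R^*O(k)$, or the powers $g^{k!}$, $g\in\Gamma$, have a common invariant subspace other than $0$ and $\mathbb R^k$.*

*Proof.* If the first alternative fails, there are $g_n\in\Gamma$ such that $g_n/\|g_n\|\to u$ with $u$ singular, and $g_n(\ker u)$ converges to a subspace $L$. Then $m$ is carried by $\mathbb P(\operatorname{im}u)\cup\mathbb P(L)$, and $\dim\operatorname{im}u+\dim L=k$.

If $\operatorname{supp}m$ does not span $\mathbb R^k$, its span is the required subspace. Otherwise $\mathbb R^k=\operatorname{im}u\oplus L$. Consider the algebra of matrices having every line of $\operatorname{supp}m$ as an eigenline. It is simultaneously diagonalizable, contains non-scalar elements, and is normalized by $\Gamma$. So $\Gamma$ permutes its joint eigenspaces, whose number lies between $2$ and $k$. ∎

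Let $G,\tau$ be as in Theorem 1, and let $\mathfrak g$ be the Lie algebra of $G$. Put $g(X)=\tau(\exp X)$ and $q=(\dim V)^2+1$.

**Lemma 7.** *There are a finite set $S\subset\mathfrak g$ containing $0$ and an integer $D$ such that, for every $C_0$, the following holds for all sufficiently small $s>0$.*

*Let $2\le k\le\dim V$. For $1\le j\le q$ let $W_j:\mathbb R^k\to V$ and $U_j:V\to\mathbb R^k$ be linear maps with $\|U_j\|,\|W_j\|,\|(U_jW_j)^{-1}\|\le C_0$. Then there is $X\in S^q$ such that no matrices $b_1,\dots,b_q$ satisfying*
$$\|b_j-U_j\,g(sX_j)\,W_j\|\le s^D\qquad(1\le j\le q)$$
*preserve a common probability measure on $\mathbb P(\mathbb R^k)$.*

It is essential below that $S$ does not depend on $C_0$.

*Proof.* **Step 1: interpolation.** Let $p=(\dim V)!$. Let $\mathcal P$ be the finite-dimensional space of restrictions to $\tau(G^\circ)^q$ of polynomials of degree at most $pq$, with any norm.

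These functions are analytic and $G^\circ$ is connected. So there is $D_0$ such that each $\Phi\in\mathcal P$ is determined by the Taylor polynomial of order $D_0$ of $\Phi(g(X_1),\dots,g(X_q))$ at $0$. Let $S\ni0$ be a grid with $D_0+1$ points in each coordinate direction of $\mathfrak g$. A polynomial of degree at most $D_0$ is determined by its values on $S^q$. Taylor's formula therefore gives, for small $s$ and $\eta:=s^{D_0}$,
$$\max_{X\in S^q}|\Phi(g(sX_1),\dots,g(sX_q))|\ge c\,\eta\,\|\Phi\|\qquad(\Phi\in\mathcal P).\tag{4}$$
Put $D=6D_0+1$. From now on constants may depend on $C_0$.

**Step 2: choice of $X_1,\dots,X_{q-1}$.** Let $\mathcal R$ be the set of rank-one operators in the closure of $\mathbb R\tau(G^\circ)$, and fix $u_0\in\mathcal R$. By irreducibility, the operators $gu_0g'$ with $g,g'\in\tau(G^\circ)$ span $\operatorname{End}V$. So the operators $U_jgu_0g'W_j$ span $\operatorname{End}\mathbb R^k$. By analyticity their trace is non-zero for a dense set of $(g,g')$, so those with non-zero trace still span.

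Choose $u_1,\dots,u_{k^2}\in\mathcal R$ successively so that the operators $U_ju_jW_j$ are linearly independent and have non-zero trace. A rank-one operator $v$ satisfies $v^p=(\operatorname{tr}v)^{p-1}v$. Hence the determinant of $k^2$ vectors in $\operatorname{End}\mathbb R^k$,
$$\Phi(g_1,\dots,g_{k^2})=\det\big((U_jg_jW_j)^p\big)_{j\le k^2},$$
is non-zero at $(u_j)$.

Since $\Phi$ is homogeneous in each variable, it is a non-zero element of $\mathcal P$. The data $(U_j,W_j)$ range over a compact set, so $\|\Phi\|\ge c$. By (4) we can fix $X_1,\dots,X_{q-1}\in S$ with $|\Phi(g(sX_1),\dots,g(sX_{k^2}))|\ge c\eta$.

Suppose that for every choice $X_q=Y\in S$ there are matrices $b_j(Y)$ within the stated distance that preserve a common measure. We derive a contradiction.

**Step 3: the invariant conformal structure barely depends on $Y$.** The $b_j(Y)$ and their inverses are bounded. Put
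$$v_j(Y)=b_j(Y)^p\big/|\det b_j(Y)|^{p/k}\qquad(j\le k^2).$$
These form a basis of $\operatorname{End}\mathbb R^k$ in which every unit matrix has coordinates $O(\eta^{-1})$. In particular they have no common non-trivial invariant subspace.

By Lemma 6 there is $T_Y$ with $\|T_Y\|=1$ that conjugates all the $b_j(Y)$, $j\le q$, into $\mathbb R^*O(k)$. It conjugates the $v_j(Y)$ into $O(k)$. So $\|T_YuT_Y^{-1}\|\le C\eta^{-1}\|u\|$ for every matrix $u$, which gives $\|T_Y^{-1}\|\le C\eta^{-1}$.

Put $\sigma_Y=T_Y^tT_Y$. Then $v_j(Y)^t\sigma_Yv_j(Y)=\sigma_Y$, and $v_j(Y)=v_j(0)+O(s^D)$. It follows that $\sigma_0^{-1}\sigma_Y$ commutes with each $v_j(0)$ up to $O(s^D\eta^{-2})$. It therefore commutes with every unit matrix up to $O(s^D\eta^{-3})$, so it is within $O(s^D\eta^{-3})$ of a scalar. Since $\sigma_0$ and $\sigma_Y$ are positive definite of norm one,
$$\sigma_Y=\sigma_0+O(s^D\eta^{-3}).$$

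**Step 4: contradiction.** Put $F(g)=T_0U_qgW_qT_0^{-1}$, and let $\Psi(g)$ be the traceless part of $F(g)^tF(g)$. The matrix $b_q(Y)$ is conformal for $\sigma_Y$. So Step 3 gives $\Psi(g(sY))=O(s^D\eta^{-5})$ for all $Y\in S$. By (4), the entries of $\Psi$ have norm $O(s^D\eta^{-6})=O(s)$ in $\mathcal P$.

These entries are homogeneous quadratic polynomials. The value of such a polynomial at a fixed $u\in\mathcal R$ is a linear function of its restriction to $\tau(G^\circ)$. Hence $\Psi(u)=O(s)$ for $u$ in a fixed finite subset of $\mathcal R$ spanning $\operatorname{End}V$.

On the other hand $\|W_qU_q\|\ge c$, so one such $u$ satisfies $|\operatorname{tr}F(u)|=|\operatorname{tr}(uW_qU_q)|\ge c$. As $F(u)$ has rank one,
$$\|\Psi(u)\|\ge(1-\tfrac1k)\|F(u)\|^2\ge\tfrac12|\operatorname{tr}F(u)|^2\ge c .$$
This is a contradiction for small $s$. ∎

## 5. Proof of Theorem 1

Take $q,S,D$ from Lemma 7 and the random paths from Lemma 3. By Lemma 3(1) there is $\delta>0$ such that any set of $\mu$-measure at most $\delta$ contains a corner with probability at most $\frac14|S|^{-2q}$.

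Let $Z=\{A:L_1(\tau A)=L_2(\tau A)\}$. For $A\in Z$, the top Oseledets space of $\tau A$ has dimension at least $2$ almost everywhere.

For rational $\gamma>0$ and an integer $\ell$, put $\varepsilon=\min(\gamma,\kappa\alpha)/4$. Call $x$ *good* for $B=\tau A$ if $x\in\Omega_B$, $\dim E_x\ge2$, and $x$ is $(\gamma,\varepsilon,\ell)$-regular. Let $Z_{\gamma,\ell}$ be the set of $A\in Z$ whose good set has measure greater than $1-\delta$. Then $Z$ is the countable union of the sets $Z_{\gamma,\ell}$.

**Claim.** *Each $Z_{\gamma,\ell}$ is nowhere dense.*

The claim implies the theorem. The functions $L_1(\tau A)$ and $(L_1+L_2)(\tau A)$ are upper semicontinuous, so their common continuity points form a residual set. By the claim $Z$ is meager, so the continuity points outside $Z$ are dense. Each of them has a neighborhood on which $L_1>L_2$.

To prove the claim, suppose that $Z_{\gamma,\ell}$ is dense in a non-empty open set $\mathcal U$. Shrink $\mathcal U$ so that the cocycles $\tau A$, $A\in\mathcal U$, and their pointwise inverses have $\alpha$-Hölder norms at most some $K\ge2$. Fix $A\in\mathcal U$. Let $\rho$ be small and put $N=N(\rho)$. No constant below depends on $\rho$.

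**Step 1: perturb in every cell.** Embed $M$ in a Euclidean space. Fix a smooth function supported in the open unit cube and equal to $1$ on a set of volume greater than $1-\delta$. Tile the space by cubes $Q$ of side $\rho$, and let $\varphi_Q$ be the rescaled copies of this function. By Fubini's theorem we can translate the tiling so that the *plateau* $\bigcup_Q\{\varphi_Q=1\}$ has $\mu$-measure greater than $1-\delta$.

Put $s=\rho^{r+2}$. In the $C^\infty$ case, choose $r$ so that $\mathcal U$ contains all smooth cocycles $C^{r+1}$-close to $A$. For each assignment $\omega=(\omega_Q)$ of elements of $S$ to the cubes meeting $M$, put
$$A_\omega=A\cdot\exp\Big(s\sum_Q\varphi_Q\,\omega_Q\Big).$$
The argument of $\exp$ has $C^{r+1}$ norm $O(\rho)$, so $A_\omega\in\mathcal U$. By density, choose $A'_\omega\in Z_{\gamma,\ell}\cap\mathcal U$ such that $B_\omega:=\tau A'_\omega$ is uniformly within $e^{-N^2}$ of $\tau A_\omega$.

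**Step 2: resample.** Choose $\omega$ uniformly at random, independently of the paths. Let $Q_j$ be the cube containing $w_j$. With probability at least $\frac34-o(1)$, the following two properties hold.

- (i) Every $w_j$ lies in the plateau.
- (ii) No point $f^nz$, with $z$ a corner and $|n|\le N$, lies in $Q_j$, except for $(z,n)=(w_j,0)$.

In that case the cubes $Q_j$ are distinct. For $X\in S^q$, let $\omega^X$ be $\omega$ with its entry at each $Q_j$ replaced by $X_j$.

Conditionally on the paths, the law of $\omega^X$ has density at most $|S|^q$ with respect to the uniform law. So the probability that (ii) holds and some corner is not good for $B_{\omega^X}$ is at most $|S|^q\cdot\frac14|S|^{-2q}$. The sum of these bounds over $X$ is $\frac14$.

For small $\rho$ we can therefore fix paths and $\omega$ satisfying (i), (ii) and

- (iii) every corner is good for every $B_X:=B_{\omega^X}$, $X\in S^q$.

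**Step 3: compare holonomies.** By (i) and (ii), for every corner $z$ and $|n|\le N$,
$$B_X^n(z)=\begin{cases}B_0^n(z)\,g(sX_j)+O(e^{-N^2/2})&\text{if }z=w_j\text{ and }n\ge1,\\[2pt] B_0^n(z)+O(e^{-N^2/2})&\text{otherwise.}\end{cases}\tag{5}$$
Write $\pi^X$, $E^X$, $H^X$, $m^X$ for the objects attached to $B_X$. Lemma 4 gives
$$\|\pi^X_z-\pi^0_z\|\le Ce^{-\gamma N/4}\quad\text{at every unmarked corner }z.\tag{6}$$

In (3), the projection is evaluated at the end of a stable leg or at the start of an unstable leg. By Lemma 3(2), these corners are unmarked.

Take $n=\lfloor c_1N\rfloor$, with $c_1\in(0,1)$ fixed so that $K^{2n}\le e^{\gamma N/8}$. Compare the $n$-th terms of (3) using (5) and (6), and bound the tails by Proposition 5(a). We obtain
$$H^X=H^0\,g(sX_j)+O(e^{-cN})$$
for the stable leg leaving $w_j$, and $H^X=H^0+O(e^{-cN})$ for every other leg.

Let $W_j$ be the product of the $B_0$-holonomies along the $j$-th path from $z_0$ to $w_j$. Let $U_j$ be the product from $w_j$ back to $z_0$. The $B_X$-holonomy around the $j$-th path is then
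$$T_j^X=U_j\,g(sX_j)\,W_j+O(e^{-cN}).$$
By Proposition 5(c), the maps $T^X_1,\dots,T^X_q$ all preserve the measure $m^X_{z_0}$ on $\mathbb P(E^X_{z_0})$.

**Step 4: conclude.** Identify $E=E^0_{z_0}$ isometrically with $\mathbb R^k$, where $k\ge2$. By (6), $\pi^0_{z_0}$ restricts to an isomorphism $\iota:E^X_{z_0}\to E$ that moves unit vectors by $O(e^{-cN})$. So for every $X\in S^q$, the matrices $b_j=\iota T_j^X\iota^{-1}$ preserve a common measure and satisfy
$$b_j=U_j\,g(sX_j)\,W_j|_E+O(e^{-cN}).$$

By Proposition 5(a) and (b), the norms of $U_j$, $W_j$ and $(U_jW_j|_E)^{-1}$ are bounded independently of $\rho$. Since $N\ge(\log\rho)^2$, we have $e^{-cN}=o(s^D)$. This contradicts Lemma 7 for small $\rho$. The claim and Theorem 1 follow. ∎

## 6. Proof of Theorem 2

Now $(f,\mu)$ has type (A) and $G=Sp(2d,\mathbb R)$. Proposition 5 still applies, since its proof used only §2.1. Suppose that $Z=\{L_1=0\}$ is dense in a non-empty open set $\mathcal U$. It suffices to reach a contradiction.

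### 6.1. A common domain for holonomies

Take $A\in Z\cap\mathcal U$ and put $\chi=\kappa\alpha/4$. For large $N_0$, the Hölder function
$$\psi=\tfrac1{N_0}\log\|A^{N_0}\|-\chi/2$$
has negative $\mu$-integral. Shrink $\mathcal U$ so that its elements $B$ have bounded Hölder norms and satisfy $\frac1{N_0}\log\|B^{N_0}\|\le\psi+\chi$. A symplectic matrix has the same norm as its inverse. So subadditivity gives
$$\log\|B^n(x)^{\pm1}\|\le C+\chi n+\sum_{j<n}\psi(f^jx)\qquad(n\ge0).$$

Define
$$c^+(x)=\sup_{n\ge0}\sum_{j=0}^{n-1}\psi(f^jx),\qquad c^-(x)=\sup_{n\ge0}\sum_{j=1}^{n}\psi(f^{-j}x),\qquad\mathcal G=\{c^++c^-<\infty\}.$$
The set $\mathcal G$ is invariant and has full $\mu$-measure. The function $c^+$ changes by a bounded amount under $f$ and along local stable leaves. The same holds for $c^-$ and local unstable leaves.

By the telescoping identity in the proof of Proposition 5(a), the limit $H^s_{xy}=\lim B^n(y)^{-1}B^n(x)$ exists whenever $B\in\mathcal U$, $c^+(x)<\infty$ and $y\in W^s(x)$. The convergence is uniform when $c^+(x)$ and the leafwise distance are bounded. So $H^s_{xy}$ is continuous in $(B,x,y)$ on such sets. The same holds for $H^u$ and $c^-$. For $B\in Z$ these are the holonomies of Proposition 5, with $\pi=I$.

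### 6.2. Extension to every center leaf

**Lemma 8.** *Let $B\in Z\cap\mathcal U$. On every center leaf $K_{\tilde x}$ there is a measurable family of probability measures $\hat m_t$ on $\mathbb P(\mathbb R^{2d})$, defined for $\nu_{\tilde x}$-almost every $t\in\mathcal G$, such that:*

1. *$B(t)\hat m_t=\hat m_{ft}$ for $\nu_{\tilde x}$-almost every $t\in\mathcal G$;*
2. *for every stable or unstable holonomy $h:K_{\tilde x}\to K_{\tilde y}$, we have $H_{t,ht}\hat m_t=\hat m_{ht}$ for $\nu_{\tilde x}$-almost every $t\in\mathcal G\cap h^{-1}\mathcal G$.*

*Proof.* Let $m$ be given by Proposition 5. Write $[\tilde x,\tilde y]=W^s_{\rm loc}(\tilde x)\cap W^u_{\rm loc}(\tilde y)$, and put $\tilde\Omega=\{\tilde x:\nu_{\tilde x}(\Omega_B\cap\mathcal G)=1\}$. By the product structure and Fubini's theorem, there is an invariant set $\Omega'\subset\tilde\Omega$ of full measure such that, for $\tilde z\in\Omega'$ and almost every $\tilde o$ within a fixed small distance of $\tilde z$, both $[\tilde z,\tilde o]$ and $[\tilde o,\tilde z]$ lie in $\tilde\Omega$.

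Fix any $\tilde x$. Given $\tilde z_n\to\tilde x$ with $\tilde z_n\in\Omega'$, let $j_n:K_{\tilde x}\to K_{\tilde z_n}$ be the holonomy through $[\tilde z_n,\tilde x]$. Call the sequence *tame* if the functions $c^\pm\circ j_n$ are bounded in $\nu_{\tilde x}$-measure on $\mathcal G$.

*Tame sequences exist.* Fix a small $\delta>0$. By Egorov's theorem and full support, there is a set $Y\subset\tilde M$ that meets every $\delta$-ball in positive measure and satisfies
$$\sup_{\tilde y\in Y}\nu_{\tilde y}\{c^++c^->R\}\to0\quad\text{as }R\to\infty .$$
Given $n$, put $Y_\pm=Y\cap B(\tilde f^{\pm n}\tilde x,\delta)$. Let $V_0$ be a neighborhood of $\tilde x$ whose iterates up to time $\pm n$ have diameter less than $\delta$. Set
$$V_1=\tilde f^{-n}[Y_+,\tilde f^nV_0],\qquad V_2=\tilde f^{n}[\tilde f^{-n}V_1,Y_-].$$
The bracket of two nearby sets of positive measure has positive measure, so we can choose $\tilde z_n\in V_2\cap\Omega'$.

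The orbit of $\tilde z_n$ shadows that of $\tilde x$ during $[-n,n]$, so $\tilde z_n\to\tilde x$. The unstable leg of $j_n$ is still local at time $n$, and its stable leg is still local at time $-n$. Thus $\operatorname{dist}(f^it,f^ij_nt)\le Ce^{-\kappa(n-|i|)}$ for $|i|\le n$. Since $\psi$ is Hölder,
$$c^\pm(j_nt)\le c^\pm(t)+C+c^\pm(f^{\pm n}j_nt).$$
The point $\tilde f^n\tilde z_n$ lies in the local stable set of a point of $Y$, and $\tilde f^{-n}\tilde z_n$ lies in the local unstable set of a point of $Y$. So the last term is bounded in measure, and the sequence is tame.

*Convergence along a tame sequence.* For almost every $\tilde o\in\tilde\Omega$ near $\tilde x$, the brackets of $\tilde o$ with all $\tilde z_n$, $n$ large, lie in $\tilde\Omega$. Let $t'_n\in K_{[\tilde z_n,\tilde o]}$ be the stable holonomy image of $j_nt$. Let $t''_n\in K_{\tilde o}$ be the unstable holonomy image of $t'_n$. Then, for almost every $t$,
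$$m_{j_nt}=H^s_{t'_n,\,j_nt}\,H^u_{t''_n,\,t'_n}\,m_{t''_n}.$$

The points $t'_n,t''_n$ converge, uniformly in $t$, to the corresponding points $t'\in K_{[\tilde x,\tilde o]}$ and $t''\in K_{\tilde o}$. The maps $t\mapsto t_n''$ preserve measure. So $m_{t''_n}\to m_{t''}$ in measure by Lusin's theorem, and $c^-(t''_n)$ is bounded in measure. By tameness and §6.1, the two holonomies also converge in measure on $\mathcal G$. Hence $m_{j_nt}$ converges in measure on $\mathcal G$ to
$$\hat m_t:=H^s_{t',t}\,H^u_{t'',t'}\,m_{t''}.\tag{7}$$

This holds for almost every nearby $\tilde o$, so the limit depends neither on $\tilde o$ nor on the tame sequence. The image of a tame sequence under $\tilde f$ is tame, which proves (1).

If $\tilde y\in W^s_{\rm loc}(\tilde x)$ is close to $\tilde x$, then $[\tilde y,\tilde o]=[\tilde x,\tilde o]$. So (7) proves (2) for short stable holonomies. The symmetric formula, through $[\tilde o,\tilde x]$, proves it for short unstable holonomies. Long holonomies reduce to short ones by (1). ∎

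### 6.3. The contradiction

**Periodic leaves.** For a periodic orbit $O$ of $\tilde f$, let $\nu_O$ be the average of the measures $\nu_{\tilde p}$, $\tilde p\in O$. By the closing lemma there are periodic orbits $O_i$ equidistributing to $\tilde\mu$. Their periods tend to infinity. By continuity of the disintegration, $\nu_{O_i}\to\mu$.

We claim that $\nu_{O_i}(\mathcal G)\to1$. Fix $a$ with $\int\psi\,d\mu<a<0$. The continuous functions $u_n=(\frac1n\sum_{j<n}\psi\circ f^j-a)^+$ satisfy $\int u_n\,d\mu\to0$. For any invariant probability $\nu$, the Birkhoff average of $\psi$ is non-negative at almost every point outside $\mathcal G$. So Jensen's and Markov's inequalities give $\nu(M\setminus\mathcal G)\le|a|^{-1}\int u_n\,d\nu$. The claim follows.

Xu's theorem [X, Theorem 1] states that if $\nu$ is an invariant probability measure and $f$ is not periodic on $\operatorname{supp}\nu$, then the cocycles with positive integrated top exponent for $\nu$ are dense in $\mathcal C(Sp(2d,\mathbb R))$. Apply it to the normalization of $\sum_i2^{-i}\nu_{O_i}|_{\mathcal G}$. We obtain $B_0\in\mathcal U$, a periodic orbit $O$, and an invariant set $I\subset\mathcal G$ with $\eta:=\nu_O(I)>0$ on which $B_0$ has a positive exponent.

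For $t\in I$, let $F_t$ be the union of two proper subspaces: the sum of the Oseledets spaces with positive exponents, and the sum of the others. Every direction outside $F_t$ is attracted to the first subspace. So, by Poincaré recurrence, every $B_0$-invariant family of measures over $I$ is carried by $\mathbb P(F_t)$.

**Heteroclinic leaves.** Choose a periodic orbit $O'\ne O$ with $\nu_{O'}(\mathcal G)>1-\eta/2$, and a point $\tilde p\in O'$. The map $\tilde f$ is transitive, so the heteroclinic points from $O'$ to $O$ are dense in the uncountable space $\tilde M$. Each such orbit has countable closure. So there are infinitely many points $\tilde z_j\in W^u(\tilde p)\cap W^s(O)$ on distinct orbits.

Let $h_j$ be the unstable holonomy $K_{\tilde p}\to K_{\tilde z_j}$ followed by the stable holonomy to a leaf over $O$. Each set $\mathcal G\cap h_j^{-1}I$ has $\nu_{\tilde p}$-measure at least $\eta/2$. So some $2d$ of these sets, say the first $2d$, intersect in a set $T$ of positive measure. For $t\in T$, the intermediate point on $K_{\tilde z_j}$ lies on $W^u(t)\cap W^s(h_jt)$, and hence belongs to $\mathcal G$.

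**Perturbation.** The union of $O$, $O'$ and the orbits of $\tilde z_1,\dots,\tilde z_{2d}$ is compact, and each $\tilde z_j$ is isolated in it. Choose smooth functions $\varphi_j$ equal to $1$ on $K_{\tilde z_j}$ and to $0$ on all other leaves over this compact set. Put $B_X=B_0\exp(\sum_j\varphi_jX_j)$ for small $X\in\mathfrak g^{2d}$.

Then $B_X=B_0$ over $O$. The $B_X$-holonomy from $t\in T$ to $h_jt$ is
$$H_j^X(t)=H^s_j(t)\exp(X_j)H^u_j(t),$$
where the outer factors are the holonomies of $B_0$.

By irreducibility and analyticity, for almost every $X_j$ the map $\exp X_j$ does not send a given non-zero subspace into a given proper subspace. Intersecting one factor at a time therefore lowers the maximal dimension at each step. So for each $t\in T$ and almost every $X$,
$$\bigcap_{j=1}^{2d}H_j^X(t)^{-1}F_{h_jt}=\{0\}.\tag{8}$$
By Fubini's theorem, fix $X$ such that $B_X\in\mathcal U$ and (8) holds for almost every $t\in T$.

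**Passing to the limit.** Take a sequence in $Z\cap\mathcal U$ converging to $B_X$, and the corresponding families $\hat m^n$ over $O\cup O'$ from Lemma 8. A subsequence converges weakly to a family $\hat m$, when tested against bounded functions that are measurable in $t$ and continuous on projective space.

The holonomies converge pointwise by §6.1, so the invariance relations pass to the limit. Thus $\hat m$ is $B_0$-invariant over $I$, and $H_j^X(t)\hat m_t=\hat m_{h_jt}$ for almost every $t\in T$ and all $j\le2d$. By (8), the probability measure $\hat m_t$ is then carried by the empty set. This contradiction proves Theorem 2. ∎
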